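\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\BB{\mathbb B}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\rd{\,\mathrm d}
\newcommand\ve{\varepsilon}
\newcommand\bp{\bar\psi}
\newcommand\hp{\hat\psi}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The random Galton board]{A quenched invariance principle for the random Galton board}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a ball falling under gravity through a stationary ergodic array of convex pegs with finite horizon, at fixed density and without friction or thermostat. If the energy is large, then for almost every array the path, rescaled by $t^{2/3}$, converges to an explicit diffusion whose depth is a power of a Bessel process of dimension $4/3$. In particular, the speed grows like $t^{1/3}$. These exponents were predicted for disordered scatterers by kinetic theory, and Chernov and Dolgopyat established them for periodic arrays. We assume neither mixing nor smallness of the disorder.
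\end{abstract}

\maketitle

\section{The problem}\label{sec:problem}
By a \emph{configuration} we mean a collection of disjoint convex domains in the plane, called pegs. Points of the plane are written $q=(x,y)$, where $x$ is the depth.

\medskip
\noindent{\bf Standing Assumption (SA1).} All configurations obey the following bounds, with a fixed $c_0>0$. The boundary of each peg has curvature in $[c_0,1/c_0]$ and, after centering, $C^{3,1}$ norm at most $1/c_0$. Distinct pegs are at distance at least $c_0$. Every segment of length $1/c_0$ contains the center of a disc of radius $c_0$ lying in a peg.\hfill$\blacksquare$

\medskip
\noindent{\bf Standing Assumption (SA2).} We are given a random configuration $\omega$ whose law is invariant and ergodic under translations by $\Z^2$.\hfill$\blacksquare$
\medskip

The board is the half-plane $x\ge0$, closed by a reflecting lid at $x=0$. We unfold the reflections in the lid and work in the whole plane.

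\medskip
\noindent{\bf Standing Assumption (SA3).} For each $\omega$, the \emph{board} is a configuration which is symmetric under $x\mapsto-x$ and has the same pegs as $\omega$ beyond some depth. Otherwise its top layer is arbitrary. The ball reflects elastically off the pegs and obeys $\ddot q=(U'(x)/2,0)$ between collisions. Here $U\ge0$ is smooth and even, with $U(x)=|x|$ for $|x|\ge1$.\hfill$\blacksquare$
\medskip

Thus the unit of time is chosen to make the acceleration of gravity $1/2$. For an example, put large discs at the points of $\Z^2$, put an independent random peg in each cell so as to close the horizon, as in~\cite{L2}, and reflect the half $x\ge0$.

Conservation of energy gives the speed
\begin{equation}\label{eq:v}
v(x)=\sqrt{V^2+U(x)}
\end{equation}
with a constant $V$. We draw the initial state from a law which is absolutely continuous on this energy surface, and consider the rescaled position
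\[
Q_L(s)=L^{-1}\bigl(|x(L^{3/2}s)|,\;y(L^{3/2}s)\bigr),\qquad s\ge0.
\]
We will prove that, for large fixed $V$ and \emph{almost every} $\omega$, the process $Q_L$ converges in law as $L\to\infty$ to
\begin{equation}\label{eq:limit}
X_s=(\mathsf R_{9as/8})^{4/3},\qquad Y_s=\gamma X_s+\sqrt{2a'}\int_0^sX_t^{1/4}\rd\mathsf B_t .
\end{equation}
Here $\mathsf R$ is a reflecting Bessel process of dimension $4/3$ started at $0$, and $\mathsf B$ is an independent Brownian motion. The constants $a,a'>0$ and $\gamma\in\R$ are not random.

Our strategy is to treat a functional $\psi$ of the rescaled path as an almost invariant function of the collision map. Let $\bp(z)$ be its average over the states leaving the peg $z$.

\begin{remark}
The expectation of $\psi$ is computed in three steps:
\begin{enumerate}
\item In every configuration, $\psi$ is close to $\bp$ in a weak sense, and $\bp$ satisfies the energy inequality of an elliptic equation.
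\item For almost every $\omega$, the rescaled $\bp$ converges in $L^2_{\mathrm{loc}}$ to a solution $u$ of a non-random equation, which degenerates at the lid.
\item The continuity of such solutions at the origin passes to $\bp$, down to the scale of one peg. This permits a fixed initial law.
\end{enumerate}
\end{remark}

\begin{remark}
As in the periodic case~\cite{CD}, we take $V$ large because a slow ball may be trapped near an elliptic orbit. Unlike in~\cite{CD}, the force is switched on smoothly within unit distance of the lid, which keeps the unfolded equation of motion smooth. Poisson configurations violate (SA1) and are not covered.
\end{remark}

The growth laws $v\sim t^{1/3}$ and $x\sim t^{2/3}$ were derived for disordered scatterers by Piasecki--Wajnryb~\cite{PW} and Krapivsky--Redner~\cite{KR}, using kinetic equations and random walk arguments. Ravishankar--Triolo~\cite{RT} obtained a diffusion limit starting from the Markov approximation. For the mechanical system with periodic pegs, Chernov--Dolgopyat~\cite{CD} proved the limit laws and recurrence; see also Dolgopyat--N\'andori~\cite{DN}. Their proof uses exponential mixing of the billiard on the torus, which has no counterpart for frozen random pegs. Results on non-periodic Lorentz gases include local ergodicity~\cite{L1}, $K$-mixing~\cite{CL}, limit theorems for local perturbations of periodic arrays~\cite{DSV}, and the reduction of certain models to walks with memory~\cite{AL}. The survey of Demers--Liverani~\cite[Section~8]{DL} discusses the open problems. We know of no earlier limit theorem for a disordered Galton board at fixed density.

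Several of our tools are classical. Standard pairs and their comparison along stable leaves come from~\cite{BBM,CM}. Stationary correctors are due to Kozlov~\cite{Ko} and Papanicolaou--Varadhan~\cite{PV}, and oscillating test functions to Murat--Tartar~\cite{MT}. Step (3) follows the compactness method of Avellaneda--Lin~\cite{AvL}.

\medskip
\noindent{\bf Structure of the paper.} The three steps are Theorems~\ref{thm:energy}, \ref{thm:hom} and~\ref{thm:origin}, proved in Sections~\ref{sec:local}, \ref{sec:hom} and~\ref{sec:origin}. Section~\ref{sec:main} combines them into the main result, Theorem~\ref{thm:main}. Appendix~\ref{sec:limit} relates the limit equation to the process~\eqref{eq:limit}.

\section{The term $\psi-\bp$}\label{sec:local}
In this section the configuration is any one satisfying (SA1). The speed is either~\eqref{eq:v} with $V$ large, or $v\equiv1$, which is the field-free billiard. The constants $C,c>0$ and $\theta<1$ may change from line to line, but they depend neither on the configuration nor on $V$.

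\subsection{Hyperbolic structure}
Label each peg by its centroid $z$. Let $M_z$ be the set of outgoing states $\xi=(r,\varphi)$ on it, where $r\in\R/\Z$ is normalized arclength and $\varphi$ is the angle with the normal. Let $T$ be the collision map on $M=\bigsqcup M_z$, let $\tau$ be the flight time, and let $z_n(\xi)$ be the peg carrying $T^n\xi$.

The map $T$ preserves the Liouville measure $\mu$, given on $M_z$ by $v\cos\varphi\rd r\rd\varphi$ times the perimeter of the peg. Thus $\mu(M_z)\asymp v(z)$. We write $\mu_z$ for the normalized restriction to $M_z$. Time reversal gives
\begin{equation}\label{eq:sym}
p_N(z,z'):=\mu(M_z\cap T^{-N}M_{z'})=p_N(z',z).
\end{equation}

Parametrized by arclength, a trajectory is that of a unit-speed particle driven by the normal component of $\nabla\log v$. This force is $O(V^{-2})$ in $C^2$, and it tends to zero as $|x|\to\infty$. We may therefore use the following standard facts, with some $\Lambda>1$. All curves and leaves are homogeneous, that is, cut at the boundaries of the usual homogeneity strips.

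\begin{enumerate}
\item[(H1)] \emph{Unstable curves} are graphs $\varphi=\varphi(r)$ in one homogeneity strip, with slope in a fixed compact subinterval of $(0,\infty)$ and with bounded second derivative. We write $|W|$ for the length of the $r$-projection. The image $T^nW$ is a countable union of unstable curves, its components. Their preimages are the \emph{$n$-cylinders} of $W$. The map $T^{-n}$ contracts each component by a factor $C\Lambda^{-n}$.

\item[(H2)] A \emph{standard pair} $\ell$ is a probability measure on an unstable curve $W$ whose log-density obeys a uniform $1/3$-H\"older bound. An example is $\mathrm dr/|W|$. We set $\nu_\ell=|W|\ell$. A \emph{standard family} is a measure $\cG=\int\ell\rd\lambda$, with mass $|\cG|$ and $Z(\cG)=\int|W|^{-1}\rd\lambda$. Its images are standard families, and
\[
Z(T^n\cG)\le C(\theta^nZ(\cG)+|\cG|).
\]
In particular $\nu_\ell(r_n<\ve)\le C\ve$, where $r_n(\xi)$ is the distance from $T^n\xi$ to the ends of its component.

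\item[(H3)] The stable leaf of $\xi\in W$ is uniformly transversal to unstable curves and extends at least $c\inf_{n\ge0}\Lambda^nr_n(\xi)$ on both sides of $\xi$. Its points hit the same pegs in the future and approach each other at the rate $C\Lambda^{-n}$. The same contraction holds for unstable leaves in the past. The maximal unstable leaves disintegrate $\mu_z$ into a standard family with $Z\le C$, and the components of the image of such a leaf are again maximal leaves.

\item[(H4)] Let $h$ be the stable holonomy from $W$ to $W'$. It is absolutely continuous, and its Jacobian satisfies $|\log J(\xi)|\le C(\angle+|\xi-h\xi|^{1/3})$, where $\angle$ is the angle between the tangents at $\xi$ and $h\xi$. If two points of its domain lie in one $n$-cylinder, then so do their images, and their values of $\log J$ differ by at most $C\theta^n$.

\item[(H5)] Let $v\equiv1$. Suppose a measurable $T$-invariant function, restricted to a set of full measure, is constant along local stable and unstable manifolds. Then it is constant almost everywhere.
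\end{enumerate}

For (H1)--(H4) see~\cite[Chapters 4, 5 and 7]{CM}, and~\cite{C1,C2} for small forces. These references treat finitely many pegs on a torus. They deduce the statements from estimates on a single flight, whose constants depend only on the bounds in (SA1) and on the size of the force; this uniformity is made explicit in~\cite{DZ}. So the statements hold for infinite configurations as well. Fact (H5) is the form in which we use Lenci's local ergodicity theorem for aperiodic gases~\cite[Section~4]{L1}, \cite[Section~2]{L2}. That theorem joins almost every two points of $M_z$ by a chain of local manifolds with junctions in a given set of full measure, and it does not require recurrence.

\subsection{Almost invariant functions}
Fix an integer $m\ge2$, to be chosen in Section~\ref{sec:main}, and put $b=4m+4$ and $p=b+4$. For a function $F$ on the pegs, let
\[
F^*(z)=\sum_{z'}(1+|z-z'|)^{-p}|F(z')| .
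\]
Both $|F(z')|$ and $F^*(z')$ are at most $(1+|z-z'|)^pF^*(z)$.

Let $\psi$ be a Borel function defined at all points having a forward orbit. Given $\sigma\in[0,\frac12]$ and a function $e$ on the pegs, we say that $\psi$ has \emph{defect} $(\sigma,e)$ if, on each $M_z$,
\begin{equation}\label{eq:defect}
|\psi-(1-\sigma)\psi\circ T|\le e(z),
\end{equation}
and the oscillation of $\psi$ on every stable leaf in $M_z$ is at most $e(z)$. We always require $\sup_{M_z}|\psi|$ and $e(z)$ to be $O(1+|z|^{2m})$.

Let $\bp(z)=\mu_z(\psi)$, and let $\hp$ be the conditional expectation of $\psi$ given the unstable leaf. Functions on the pegs are also regarded as functions on $M$. Write $z\sim z'$ if $|z-z'|\le C_0$. Here $C_0$ is so large that $z_0\sim z_1$ always, and that any $z,z'$ are joined by a chain of $O(1+|z-z'|)$ neighbors. Define
\[
G(z)=\max_{z'\sim z}|\bp(z')-\bp(z)|+\sup_{\ell\text{ in }M_z}|\nu_\ell(\psi-\bp(z))|,
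\qquad K=G^*+e^*+\sigma|\bp| .
\]
In the next three lemmas $z$ is fixed and $\psi'=\psi-\bp(z)$.

\begin{lem}\label{lem:family}
Let $\nu$ be a measure on $M_z$ such that $T^n\nu$ is a standard family whose mass and $Z$ are at most $\delta$. Then $|\nu(\psi')|\le C\delta(1+n)^{p+1}K(z)$. Consequently
\begin{equation}\label{eq:L2}
|\ell(\psi')|\le C\bigl(1+\bigl|\log|W|\bigr|\bigr)^{p+1}K(z)
\quad\text{and}\quad
\|\hp-\bp\|_{L^2(\mu_z)}\le CK(z).
\end{equation}
\end{lem}
\begin{proof}
Iterating~\eqref{eq:defect} gives $|\psi'-(1-\sigma)^n\psi'\circ T^n|\le C(1+n)^{p+1}K(z)$ on $M_z$. A pair $\ell$ of the family $T^n\nu$ lies in some $M_{z'}$ with $|z'-z|\le Cn$, so
\[
|\ell(\psi')|\le G(z')/|W|+|\bp(z')-\bp(z)|\le C(1+n)^p(1+|W|^{-1})K(z).
\]
Integration over the family proves the first claim. By (H2) it applies to a single pair, with $\delta=C$ and $n=O(1+|\log|W||)$. The $L^2$ bound follows because $\int|W|^{-1}\rd\mu_z\le C$.
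\end{proof}

On a standard pair, let $E_n$ denote conditional expectation given the $n$-cylinder.

\begin{lem}\label{lem:test}
Let $\nu=\nu_\ell$ with $\ell$ in $M_z$, and let $0<\eta\le1$. Suppose that
\[
|g|\le C,\qquad\nu|g|\le C\eta,\qquad\nu|g-E_ng|\le C\eta^{-3}\theta^n\quad(n\ge0).
\]
Then $|\nu(g\psi')|\le C\eta^{9/10}K(z)$.
\end{lem}
\begin{proof}
Write $g=\sum g_n$, where $g_0=E_0g$ and $g_n=E_ng-E_{n-1}g$. Then $\nu|g_n|\le C\delta_n$ with $\delta_n=\min(\eta,\eta^{-3}\theta^n)$. The positive and negative parts $g_n^\pm$ are bounded and constant on $n$-cylinders. Hence $T^n(g_n^\pm\nu)$ is a standard family with mass at most $C\delta_n$ and $Z\le C$. After $O(|\log\delta_n|)$ further steps we have $Z\le C\delta_n$. Lemma~\ref{lem:family} gives
\[
|\nu(g\psi')|\le CK(z)\sum_n\delta_n(1+n+|\log\delta_n|)^{p+1}\le C\eta(1+|\log\eta|)^{p+2}K(z).\qedhere
\]
\end{proof}

Call a function $g$ on $M_z$ \emph{regular} if it is bounded and $\nu_\ell|g-E_ng|\le C\theta^n$ on every unstable leaf. Lipschitz functions are regular. Taking $\eta=1$ and integrating over the leaves, we get
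\begin{equation}\label{eq:regular}
|\mu_z(g\psi')|\le C_gK(z)\qquad\text{for regular }g.
\end{equation}

\begin{lem}\label{lem:close}
Let $W,W'\subset M_z$ be unstable curves over the same arc of small length $s$, at uniform distance $O(s^2)$. Then
\[
\Bigl|\frac1s\int_W\psi\rd r-\frac1s\int_{W'}\psi\rd r\Bigr|\le C\bigl(s^{1/3}K(z)+e(z)\bigr).
\]
\end{lem}
\begin{proof}
On $W$ define
\[
\rho=\min\bigl(1,\inf_n\Lambda^{n/2}r_n\bigr),\qquad\chi=\min\bigl(1,(s^{-3/2}\rho-1)_+\bigr),
\]
and define $\chi'$ on $W'$ in the same way. By (H2), $\int(1-\chi)\rd r\le Cs^{3/2}$. By (H3), the holonomy $h$ is defined where $\chi>0$, and $h^{-1}$ is defined where $\chi'>0$. The second derivatives of the curves are bounded, so their slopes differ by $O(s)$. Thus $J=1+O(s^{2/3})$ by (H4).

Put $\beta=\chi\cdot\chi'\circ h$ and $\beta'=\chi'\cdot\chi\circ h^{-1}$, with the value $0$ where the first factor vanishes. A change of variables gives
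\[
\int_W\psi'\rd r-\int_{W'}\psi'\rd r=\int_W(1-\beta J)\psi'\rd r-\int_{W'}(1-\beta')\psi'\rd r+O(se(z)).
\]
Both $1-\beta J$ and $1-\beta'$ have $L^1$ norm $O(s^{3/2})$.

The set where $r_j<\Lambda^{-j/2}$ for some $j>n/2$ has measure $O(\theta^n)$. For $j\le n/2$, the function $\Lambda^{j/2}r_j$ oscillates by at most $C\Lambda^{-n/4}$ on an $n$-cylinder. So, off a set of measure $O(\theta^n)$, the oscillation of $\chi$ on each $n$-cylinder is $O(s^{-3/2}\theta^n)$. The same holds for $\chi'$, and then by (H4) for $\beta J$ and $\beta'$. Lemma~\ref{lem:test} with $\eta=s^{3/2}$ bounds both integrals on the right by $Cs^{27/20}K(z)$.
\end{proof}

\subsection{A Poincar\'e inequality}
Let $\Pi\hp$ be the conditional expectation of $\hp\circ T$ given the unstable leaf. By (H3), $E_n(\psi\circ T^n)=\hp\circ T^n$ on leaves. Hence
\begin{equation}\label{eq:Pi}
|\hp-(1-\sigma)\Pi\hp|\le e .
\end{equation}
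The quantity
\[
D(z)=\|\hp\circ T-\Pi\hp\|_{L^2(\mu_z)}
\]
measures how much one further collision reveals about $\psi$. It turns out to control $G$.

\begin{prop}\label{prop:poincare}
For every $\eta>0$ there are $\ve>0$ and $C_\eta$ such that, if $\sigma\le\ve$ and either $V\ge1/\ve$ or $v\equiv1$, then
\[
G\le\eta G^*+C_\eta\bigl(D^*+e^*+\sigma|\bp|\bigr).
\]
\end{prop}
\begin{proof}
Suppose not. Then there is a sequence of systems and functions, whose index we suppress, such that the force and $\sigma$ tend to zero and, at a peg which we translate to the origin,
\[
G^*(0)=1,\qquad G(0)>\eta,\qquad (D^*+e^*+\sigma|\bp|)(0)\to0 .
\]
Subtracting $\bp(0)$ from $\psi$ adds only $\sigma|\bp(0)|$ to $e$, so we may assume $\bp(0)=0$. Along a subsequence the configurations converge locally in $C^3$, and we identify corresponding pegs. With $K_z=(1+|z|)^p$, both $K(z)$ and $|\bp(z)|$ are at most $CK_z$. Moreover $D(z)\to0$ and $e(z)\to0$. By~\eqref{eq:L2} and~\eqref{eq:Pi},
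\begin{equation}\label{eq:almost}
\hp\circ T-\hp\to0\quad\text{in }L^2(\mu_z)\text{ for each }z .
\end{equation}

\emph{Step 1.} Let $g$ be regular on $M_z$, with constants uniform along the sequence, and let $\ell$ denote the leaf measures. We claim that
\begin{equation}\label{eq:factor}
\ell(g\psi)-\ell(g)\hp\to0\quad\text{in }L^1(\mu_z).
\end{equation}
The left side equals
\[
\ell\bigl((g-E_ng)(\psi-\bp(z))\bigr)+\ell\bigl(E_ng\cdot(E_n\psi-\hp)\bigr).
\]
By Lemma~\ref{lem:test}, the first term has $L^1$ norm at most $C\theta^nK_z$. For fixed $n$, the second term tends to zero, because $E_n\psi-(1-\sigma)^n\hp\circ T^n\to0$ by~\eqref{eq:defect} and $\hp\circ T^n-\hp\to0$ by~\eqref{eq:almost}. This proves~\eqref{eq:factor}.

\emph{Step 2.} We show that $\hp$ is precompact. Let $1/s$ be a large integer. Divide $M_z$ into columns of $r$-width $s$, and subdivide these by a square grid of mesh $s^4$. Call $\xi$ good if its leaf crosses its column completely and $\xi$ is at distance at least $s^2$ from the sides of the column. The other points have measure $O(s)$.

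For good $\xi$, let $I(\xi)$ be the $\mathrm dr$-average of $\psi$ over the part of the leaf inside the column. For each column, apply~\eqref{eq:factor} to the function which equals $\mathrm dr/\mathrm d\nu_\ell$ on these parts and vanishes elsewhere. It follows that $I-\hp\to0$ in $L^1$ on the good set.

Consider two good points in one square. Their leaves are equal or disjoint, so we may assume that the difference $\Delta$ of the two graphs is nonnegative. At the abscissa $r$ of either point, $\Delta(r)=O(s^4)$. Since $\Delta(r\pm s^2)\ge0$ and $\Delta''$ is bounded, $\Delta'(r)=O(s^2)$. Hence $\Delta=O(s^2)$ on the whole column. By Lemma~\ref{lem:close}, $I$ oscillates by at most $Cs^{1/3}K_z+o(1)$ on each square. Using~\eqref{eq:L2} on the bad set, we find a function $f_s$, constant on squares, with
\begin{equation}\label{eq:step}
\|\hp-f_s\|_{L^1(\mu_z)}\le Cs^{1/3}K_z+o(1).
\end{equation}
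So, along a subsequence, $\hp$ converges in $L^1$ on every $M_z$ to a function $f$. This function satisfies~\eqref{eq:step} without the $o(1)$, for suitable $f_s$.

\emph{Step 3.} We show that $f=0$. The collision maps converge almost everywhere to the field-free map of the limit configuration. Their invariant densities, divided by the speed at the origin, converge locally uniformly. Thus~\eqref{eq:almost} shows that $f$ is invariant under the limit map, which we denote by $T$ in this step.

Take $s_n\asymp\Lambda^{-n/10}$. In $n$ steps an orbit from $M_z$ can reach only $O(n^2)$ pegs. By~\eqref{eq:step} and the Borel--Cantelli lemma, almost every $\xi$ has the following two properties: $(f-f_{s_n})(T^{\pm n}\xi)\to0$, and $T^{\pm n}\xi$ is eventually at distance at least $s_n^5$ from the grid of mesh $s_n^4$. Two such points on a local stable or unstable manifold eventually fall in a common square, so $f$ takes the same value at both. By (H5), $f$ is constant. The constant is $\lim\bp(0)=0$. In particular $\bp(z)\to0$ for every $z$.

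\emph{Step 4.} Since $G(0)>\eta$, there are now standard pairs $\ell$ in $M_0$ with $|\nu_\ell(\psi)|>\eta/2$. Cut the curve $W$ of $\ell$ by the columns, discard two pieces at each end, and call the remaining pieces $W_j$. Let $c_j$ be a value of $\mathrm d\nu_\ell/\mathrm dr$ on $W_j$. The function $1-\sum c_j1_{W_j}\mathrm dr/\mathrm d\nu_\ell$ has $L^1$ norm $O(s^{1/3})$ and is H\"older apart from $O(1/s)$ jumps. Lemma~\ref{lem:test} gives
\[
\nu_\ell(\psi)=\sum_jc_j\int_{W_j}\psi\rd r+O(s^{3/10}).
\]
Each $W_j$ is at distance at least $cs$ from the boundary of its homogeneity strip. Its translates in $\varphi$ by at most $s^2$ are therefore unstable curves. We replace $W_j$ by these translates, using Lemma~\ref{lem:close}, and average over the translation with a Lipschitz density. The result is
\[
\nu_\ell(\psi)=\mu_0(g\psi)+O(s^{3/10})+o(1),
\]
where $g$ is Lipschitz on each column, with bounds depending only on $s$. By Steps 1 and 3, $\mu_0(g\psi)=\mu_0(g\hp)+o(1)\to0$. For small $s$ this is a contradiction.
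\end{proof}

\subsection{The energy inequality}
Given a center $q\in\R^2$ and a scale $R\ge1$, write
\[
w(z)=(1+|z-q|/R)^{-b},\qquad \av{F}_R=\frac{\int wF\rd\mu}{\int w\rd\mu}.
\]

\begin{thm}\label{thm:energy}
There is $\ve_0>0$ such that, if $\sigma\le\ve_0$, $R\ge1/\ve_0$, and either $V\ge1/\ve_0$ or $v\equiv1$, then every $\psi$ with defect $(\sigma,e)$ satisfies
\[
\av{K^2+\sigma\bp^2}_R\le C\av{R^{-2}\bp^2+e^2+e|\bp|}_R .
\]
\end{thm}
\begin{proof}
All averages below are finite by the growth condition. The weights $\mu(M_z)w(z)$ at two pegs have ratio at most $C(1+|z-z'|)^{b+1}$. Since $p=b+4$, the Cauchy--Schwarz inequality gives $\av{(F^*)^2}_R\le C\av{F^2}_R$. Proposition~\ref{prop:poincare} with a small $\eta$ then yields
\begin{equation}\label{eq:KD}
\av{K^2}_R\le C\av{D^2+e^2+\sigma^2\bp^2}_R .
\end{equation}

We estimate $\av{\hp^2\circ T-\hp^2}_R$ in two ways. First, $\mu_z(\hp^2\circ T)=D(z)^2+\mu_z((\Pi\hp)^2)$, and $(\Pi\hp)^2\ge(1+\sigma)\hp^2-8e|\hp|$ by~\eqref{eq:Pi}. Together with~\eqref{eq:L2}, this gives
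\[
\av{\hp^2\circ T-\hp^2}_R\ge\av{D^2+\sigma\bp^2}_R-C\av{e|\bp|+eK}_R .
\]
Second, invariance of $\mu$ and the symmetry~\eqref{eq:sym} give
\[
\int w(\hp^2\circ T-\hp^2)\rd\mu=\int(w-w\circ T)\Bigl(\hp^2\circ T-\frac{\bp^2+\bp^2\circ T}2\Bigr)\rd\mu .
\]
Here $|w-w\circ T|\le CR^{-1}w\circ T$. By~\eqref{eq:L2} and the definition of $G$,
\[
\av{\hp^2\circ T-\hp^2}_R\le CR^{-1}\av{K|\bp|+K^2}_R .
\]
Combining the two estimates with~\eqref{eq:KD}, we obtain
\[
\av{K^2+\sigma\bp^2}_R\le C\av{R^{-1}K|\bp|+R^{-1}K^2+eK+e|\bp|+e^2+\sigma^2\bp^2}_R .
\]
For small $\ve_0$, Young's inequality completes the proof.
\end{proof}

\begin{cor}\label{cor:move}
Let $V\ge1/\ve_0$ or $v\equiv1$. For $n,\rho\ge1$ and every disc $\BB$ of radius at least $\rho$,
\[
\mu\Bigl\{z_0\in\BB,\ \max_{k\le n}|z_k-z_0|>\rho\Bigr\}\le C\Bigl(\frac n{\rho^2}\Bigr)^m\int_\BB v\rd q .
\]
\end{cor}
\begin{proof}
Note that the measure $v\rd q$ is doubling, uniformly in $V$. Let $\sigma\le\ve_0$ and $F(z)=(\sigma|z-q|^2)^m$. The function $\psi=\sigma\sum_k(1-\sigma)^kF(z_k)$ has defect $(\sigma,\sigma F)$. Theorem~\ref{thm:energy}, with $R$ a large multiple of $\sigma^{-1/2}$, gives $\av{\bp^2}_R\le C\av{F^2}_R\le C$. Hence
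\begin{equation}\label{eq:moment}
\sigma\sum_k(1-\sigma)^k\int_{z_0\in\BB'}|z_k-z_0|^{2m}\rd\mu\le C\sigma^{-m}\int_{\BB'}v
\end{equation}
for every disc $\BB'$ of radius $\sigma^{-1/2}$. By covering, the same holds for larger discs.

We may assume $\rho\ge2\sqrt n$. Let $f(z)=(\rho/2-|z-q|)_+$, let $\BB'$ be its support, and put $\Delta_k=\|f(z_k)-f(z_0)\|_{L^{2m}(\mu)}$. By~\eqref{eq:sym},
\[
\Delta_k^{2m}\le2\int_{z_0\in\BB'}|z_k-z_0|^{2m}\rd\mu .
\]
Average the inequality $\Delta_j\le\Delta_k+\Delta_{j-k}$ over $k\le j$ and use~\eqref{eq:moment} with $\sigma=1/j$. This gives $\Delta_j^{2m}\le Cj^m\int_{\BB'}v$ for $1/\ve_0\le j\le n$, and the bound is trivial for smaller $j$. As $m\ge2$ and $\mu$ is invariant, dyadic chaining yields
\[
\int\max_{k\le n}|f(z_k)-f(z_0)|^{2m}\rd\mu\le Cn^m\int_{\BB'}v .
\]
If $|z_0-q|\le\rho/4$ and $|z_k-z_0|>\rho$, then $f$ changes by at least $\rho/4$. Now cover $\BB$ by discs of radius $\rho/4$.
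\end{proof}

\section{The term $\bp-u$}\label{sec:hom}
From now on $T$ and $\mu$ refer to the board, with $V\ge1/\ve_0$ fixed, and constants may depend on $V$. The averages $\av{\,\cdot\,}_R$ are centered at the origin, so their normalization is of order $R^{5/2}$.

\subsection{The effective matrix}
Let $c_N(z,z')$ be the kernel~\eqref{eq:sym} of the \emph{field-free} billiard in $\omega$. For fixed $N$,
\begin{equation}\label{eq:deep}
p_N(z,z')/v(z)-c_N(z,z')\to0\quad\text{uniformly as the depth of $z$ tends to $+\infty$.}
\end{equation}
Indeed, the force tends to zero, the configurations in (SA1) form a compact set, and almost every orbit segment depends continuously on the configuration and the force.

For a $\Z^2$-stationary function $F(\omega,z,z')$, put
\[
[F]=\frac1{2N}\,\mathbb E\sum_{z\in[0,1)^2}\sum_{z'}c_N(z,z')F(\omega,z,z').
\]
For a bounded stationary $\R^2$-valued function $\chi(\omega,z)$, let
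\[
\Theta_\chi(z,z')=z'-z+\chi(z')-\chi(z).
\]
Let $\Theta$ be the element of least norm $[|\Theta|^2]^{1/2}$ in the closure of these fields. It is antisymmetric and orthogonal to all the differences $\chi(z')-\chi(z)$. Hence, almost surely,
\begin{equation}\label{eq:sol}
\sum_{z'}c_N(z,z')\Theta(z,z')=0=\sum_{z}c_N(z,z')\Theta(z,z'),
\end{equation}
and
\[
A_N:=[\Theta\otimes\Theta]=[\Theta\otimes(z'-z)].
\]
Corollary~\ref{cor:move}, with $v\equiv1$ and $m=2$, shows that $\operatorname{tr}A_N\le[|z'-z|^2]\le C$ for all $N$. We fix a limit point $A$ of the sequence $A_N$. It is a symmetric nonnegative matrix, chosen without reference to $m$, $V$ or the top layer.

Write $Q=(X,Y)$ for macroscopic coordinates. Let $\mathbf A(Q)$ equal $A$ for $X>0$, and equal $A$ with its off-diagonal entries negated for $X<0$. Define
\[
\cE(u,\zeta)=\int_{\R^2}|X|^{1/2}\,\mathbf A\nabla u\cdot\nabla\zeta\rd Q .
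\]
Let $\cH$ be the space of functions $u$ for which $|X|^{1/2}(u^2+|\nabla u|^2)$ is locally integrable. Since $|X|^{1/2}$ is a Muckenhoupt $A_2$ weight, smooth functions are locally dense in $\cH$.

We will use the ergodic theorem in the following form. If $F(\omega,z)$ is stationary and integrable, then almost surely $R^{-2}\sum_zF(\omega,z)\delta_{z/R}$ converges vaguely to Lebesgue measure times the mean of $F$ per unit area. It is needed for only countably many $F$, built from the field-free billiard. We fix $\omega$ in the resulting set of full measure.

\subsection{The limit equation}
The defect appropriate to the scale $R$ is
\[
e_R(z)=R^{-2}+R^{-3/2}/v(z).
\]
Since $v\asymp(1+|x|)^{1/2}$, we have $\av{e_R^2}_R\le CR^{-4}$ and $\int_{|z_0|\le\rho R}e_R\rd\mu\le C_\rho R^{1/2}$. If $\psi$ has defect $(0,e_R)$ and $\av{\bp^2}_R\le1$, then Theorem~\ref{thm:energy} gives
\begin{equation}\label{eq:K}
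\sum_{|z|\le\rho R}v(z)K(z)^2\le C_\rho R^{1/2}.
\end{equation}
Define $u_R(Q)$ by taking the value of $\bp$ at the peg nearest to $RQ$ and mollifying at scale $1/R$. For $|RQ-z|\le C$ we then have $|u_R(Q)-\bp(z)|\le CK(z)$ and $|\nabla u_R(Q)|\le CRK(z)$.

\begin{thm}\label{thm:hom}
Let $R\to\infty$ along a sequence, and let $\psi=\psi_R$ have defect $(0,e_R)$ and satisfy $\av{\bp^2}_R\le1$. Then, along a subsequence, $u_R$ converges in $L^2_{\mathrm{loc}}(\R^2)$ to some $u\in\cH$, with
\begin{equation}\label{eq:H1}
\int_{|Q|\le\rho}|X|^{1/2}(u^2+|\nabla u|^2)\rd Q\le C_\rho .
\end{equation}
Along this subsequence, for every $\zeta\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:hom}
R^{-1/2}\int\zeta(z_0/R)(\psi-\psi\circ T)\rd\mu\to\cE(u,\zeta).
\end{equation}
\end{thm}
\begin{proof}
By~\eqref{eq:K}, the functions $u_R$ satisfy~\eqref{eq:H1}. As $|X|^{-5/6}$ is locally integrable, H\"older's inequality bounds them in $W^{1,5/4}_{\mathrm{loc}}$. This space embeds compactly in $L^2_{\mathrm{loc}}$, which proves the first assertion.

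Fix $N$, and fix $\chi$ with $[|\Theta_\chi-\Theta|^2]\le1$. Extend $\chi$ to the board by zero in the top layer and by mirror symmetry. Set
\[
\Phi(z)=\zeta(z/R)+R^{-1}\nabla\zeta(z/R)\cdot\chi(z).
\]
The function $\Phi(z_{-N})$ is constant on unstable leaves. Invariance of $\mu$ and~\eqref{eq:sym} therefore give
\begin{equation}\label{eq:identity}
\begin{split}
\int\Phi(z_0)(\psi-\psi\circ T^N)\rd\mu
&=\frac12\sum_{z,z'}p_N(z,z')\bigl(\Phi(z')-\Phi(z)\bigr)\bigl(\bp(z')-\bp(z)\bigr)\\
&\quad+\int\bigl(\Phi(z_0)-\Phi(z_{-N})\bigr)(\hp-\bp)\rd\mu .
\end{split}
\end{equation}
We divide by $NR^{1/2}$ and let $R\to\infty$ in each term.

The left side of~\eqref{eq:identity} equals $\sum_{k<N}\int\Phi(z_{-k})(\psi-\psi\circ T)\rd\mu$, and $\Phi(z_{-k})=\zeta(z_0/R)+O(1/R)$. After the division it differs from the left side of~\eqref{eq:hom} by $o(1)$.

For $|z'-z|\le CN$ we have $R(\Phi(z')-\Phi(z))=\nabla\zeta(z/R)\cdot\Theta_\chi+O(1/R)$. By~\eqref{eq:deep} and the ergodic theorem,
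\[
\limsup_{R\to\infty}R^{-1/2}\int\bigl(\Phi(z_0)-\Phi(z_{-N})\bigr)^2\rd\mu\le CN[|\Theta_\chi|^2]\le CN .
\]
By~\eqref{eq:L2}, \eqref{eq:K} and the Cauchy--Schwarz inequality, the last term of~\eqref{eq:identity} thus contributes at most $CN^{-1/2}$ in the limit. Here $C$ does not depend on $N$ or $\chi$.

It remains to treat the sum. We consider the half $X>0$, the other half being symmetric. Let $\Xi$ be $|X|^{1/2}\nabla\zeta$ multiplied by a smooth cutoff which vanishes for $X\le\delta$ and equals one for $X\ge2\delta$. Put
\[
S_R=\frac1{2NR}\sum_{z,z'}c_N(z,z')\,\Xi(z/R)\cdot\Theta(z,z')\bigl(\bp(z')-\bp(z)\bigr).
\]
Use~\eqref{eq:deep}, \eqref{eq:K}, the Cauchy--Schwarz inequality and the ergodic theorem. They show that the contribution of this half differs from $S_R$, in the limit, by at most
\[
C_{N,\chi}\,\delta^{1/2}+C_N[|\Theta_\chi-\Theta|^2]^{1/2}.
\]
By~\eqref{eq:sol} we may drop $\bp(z)$ from $S_R$, and then replace $\Xi(z/R)$ by
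\[
\Xi(z/R)-\Xi(z'/R)=-R^{-1}\mathrm D\Xi(z'/R)(z'-z)+O(R^{-2}).
\]
The stationary matrices $(2N)^{-1}\sum_zc_N\,\Theta\otimes(z'-z)$ are square integrable and have mean $A_N$ per unit area. After rescaling they converge weakly in $L^2_{\mathrm{loc}}$, while $\bp$ converges strongly. Hence
\[
S_R\to-\int u\sum_{i,j}(A_N)_{ij}\,\partial_j\Xi_i\rd Q=\int\Xi\cdot A_N\nabla u\rd Q .
\]
Now let $\delta\to0$, then let $\Theta_\chi\to\Theta$, and finally let $N\to\infty$ with $A_N\to A$.
\end{proof}

\begin{cor}\label{cor:positive}
The matrix $A$ is positive definite.
\end{cor}
\begin{proof}
Suppose that $A\mathbf n=0$ for a unit vector $\mathbf n$, and let $F_k(Q)=\sin(k\,\mathbf n\cdot Q)$. With $\sigma=R^{-2}$, the function $\psi=\sigma\sum_n(1-\sigma)^nF_k(z_n/R)$ satisfies
\[
\psi-\psi\circ T=\frac{\sigma}{1-\sigma}\bigl(F_k(z_0/R)-\psi\bigr).
\]
Theorem~\ref{thm:hom} gives limits $u_k$ such that
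\[
\kappa_0\int|X|^{1/2}(F_k-u_k)\zeta\rd Q=\cE(u_k,\zeta),
\]
where $\kappa_0>0$ is the mean field-free collision measure per unit area. By~\eqref{eq:H1}, the $u_k$ are precompact in $L^2_{\mathrm{loc}}$.

Take $\zeta=F_k\zeta_0$, with $\zeta_0\ge0$ nonzero and supported in $X>0$. As $A\nabla F_k=0$, the right side equals $-\int u_kF_k\operatorname{div}(|X|^{1/2}A\nabla\zeta_0)$. Since $F_k\to0$ weakly, we obtain $\int|X|^{1/2}F_k^2\zeta_0\to0$, which is false.
\end{proof}

\section{The term $P(\psi)-\av{\bp}_R$}\label{sec:origin}
Let $P$ be a probability measure on $M$ whose density with respect to $\mu$ is Lipschitz and supported on finitely many pegs. From here on, constants may depend on $P$ and on the board.

We use the regularity theorem of Fabes--Kenig--Serapioni~\cite[Section~2.3]{FKS} for equations with $A_2$ weights. By Corollary~\ref{cor:positive}, it provides $\alpha\in(0,\frac12)$, depending only on $A$, with the following property. If $u\in\cH$ and $\cE(u,\zeta)=0$ for all $\zeta\in C_c^\infty$, then $u$ has a continuous version, and
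\begin{equation}\label{eq:FKS}
|u(0)|+\sup_{0<|Q|\le1}\frac{|u(Q)-u(0)|}{|Q|^{2\alpha}}\le C\Bigl(\int_{|Q|\le2}|X|^{1/2}u^2\rd Q\Bigr)^{1/2}.
\end{equation}
Write $\osc_R\psi=\min_{c\in\R}\av{(\bp-c)^2}_R^{1/2}$.

\begin{lem}\label{lem:decay}
There are $\varrho,\delta\in(0,1)$ and $R_0$ such that the following holds for $R\ge R_0$. If $\psi$ has defect $(0,\delta e_R)$ and $\osc_R\psi\le1$, then $\osc_{\varrho R}\psi\le\varrho^\alpha$.
\end{lem}
\begin{proof}
Fix a small $\varrho$, and suppose there are counterexamples with $\delta\to0$ and $R\to\infty$. Subtracting constants, we may assume $\av{\bp^2}_R\le1$. Theorem~\ref{thm:hom} gives a limit $u$. The left side of~\eqref{eq:hom} is $O(\delta)$, so~\eqref{eq:FKS} applies to $u$.

Consider $\av{(\bp-u(0))^2}_{\varrho R}$. In the limit, the pegs with $|z|\le R$ contribute at most
\[
C\varrho^{-5/2}\int_{|Q|\le1}|X|^{1/2}(1+|Q|/\varrho)^{-b}|Q|^{4\alpha}\rd Q\le C\varrho^{4\alpha}.
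\]
For $|z|>R$, the normalized weight at scale $\varrho R$ is at most $C\varrho^{b-5/2}$ times that at scale $R$. So these pegs contribute at most $C\varrho^{b-5/2}$. For small $\varrho$ the total is less than $\varrho^{2\alpha}$, a contradiction.
\end{proof}

\begin{thm}\label{thm:origin}
If $|\psi|\le1$ and $\psi$ has defect $(0,e_L)$, then
\[
|P(\psi)-\av{\bp}_R|\le C(R/L)^\alpha\qquad\text{for }1\le R\le L .
\]
\end{thm}
\begin{proof}
We may assume that $L$ is large. Let $R_j=\varrho^jL$, and note that $e_L\le\varrho^{3j/2}e_{R_j}$. Apply Lemma~\ref{lem:decay} inductively to $\delta\varrho^{-\alpha j}\psi$ at scale $R_j$. This gives $\osc_{R_j}\psi\le\delta^{-1}\varrho^{\alpha j}$ as long as $R_j\ge R_0$.

The weights at comparable scales are comparable. Therefore $\osc_R\psi\le C(R/L)^\alpha$ for all $1\le R\le L$, and the means of $\bp$ at two comparable scales differ by at most $C\osc_R\psi$. Summing a geometric series, we get $|\av{\bp}_R-c|\le C(R/L)^\alpha$, where $c=\av{\bp}_{1/\ve_0}$.

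Finally, apply Theorem~\ref{thm:energy} to $\psi-c$ at the fixed scale $1/\ve_0$. On the support of $P$ we obtain $K(z)+|\bp(z)-c|\le CL^{-\alpha}$. By~\eqref{eq:regular}, $|P(\psi)-c|\le CL^{-\alpha}$.
\end{proof}

\begin{cor}\label{cor:visits}
Let $B\subset M$ be determined by $(z_n)_{n\ge0}$. For $L\ge2$,
\[
L^{-2}\sum_{0\le n\le L^2}P(T^{-n}B)\le C\bigl(\mu(B)L^{-5/2}\bigr)^{\alpha/3}+CL^{-\alpha}.
\]
\end{cor}
\begin{proof}
We may assume that $\beta=\mu(B)L^{-5/2}$ is at most one. With $\sigma=L^{-2}$, the function $\psi=\sigma\sum_n(1-\sigma)^n1_B\circ T^n$ has defect $(0,e_L)$ and integral $\mu(B)$. For $R=\max(1,\beta^{1/3}L)$ we have $\av{\bp}_R\le C\mu(B)R^{-5/2}\le C\beta^{1/6}$. Now use Theorem~\ref{thm:origin}.
\end{proof}

\section{Conclusions}\label{sec:main}
The exponent $\alpha$ depends only on $A$, and hence not on $m$ or $V$. We now fix $m\ge6/\alpha$ and let $V_0=1/\ve_0$ for this $m$.

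\subsection{Tightness and identification of the limit}

\begin{lem}\label{lem:tight}
Under $P$, the processes $Q_L$ are tight in $C([0,\infty),\R^2)$ as $L\to\infty$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:contain}
\lim_{H\to\infty}\limsup_{L\to\infty}P\Bigl(\max_{n\le L^2}|z_n|>HL\Bigr)=0 .
\end{equation}
It suffices to take $L=2^J$. Put $\rho_j=H2^{(j+J)/2}$ and $\mathcal A_j=\{\max_{n\le4^j}|z_n|>\rho_j\}$. Flights have bounded length, so $P(\mathcal A_j)=0$ for $j\le J/3$ and large $H$. On $\mathcal A_{j+1}\setminus\mathcal A_j$, the orbit lies at all times $n\le4^j$ in the set
\[
B_j=\Bigl\{|z_0|\le\rho_j,\ \max_{k\le4^{j+1}}|z_k-z_0|>\rho_j/3\Bigr\}.
\]
Corollary~\ref{cor:move} gives $\mu(B_j)2^{-5j/2}\le C(2^j/\rho_j)^{2m-5/2}$. By Corollary~\ref{cor:visits} at scale $2^j$,
\[
P(\mathcal A_{j+1}\setminus\mathcal A_j)\le C\bigl(H^{-1}2^{(j-J)/2}\bigr)^{(2m-5/2)\alpha/3}+C2^{-\alpha j}.
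\]
Summing over $\lfloor J/3\rfloor\le j<J$ proves~\eqref{eq:contain}.

Next fix $\eta>0$, and suppose that $|z_{n+k}-z_n|>\eta L$ for some $n\le L^2$ and $k\le\delta L^2$. For small $\delta$, the case $n\le\delta L^2$ is unlikely by~\eqref{eq:contain} at scale $\sqrt{2\delta}L$. In the other case, outside the event in~\eqref{eq:contain}, the orbit spends at least $\delta L^2$ of the times up to $L^2$ in
\[
B=\Bigl\{|z_0|\le HL,\ \max_{k\le2\delta L^2}|z_k-z_0|>\eta L/2\Bigr\}.
\]
We have $\mu(B)\le C_{H,\eta}\delta^mL^{5/2}$. By Corollary~\ref{cor:visits}, the probability of this is at most $C_{H,\eta}\delta^{-1}(\delta^2+L^{-\alpha})$. So the interpolated paths $s\mapsto z_{\lfloor sL^2\rfloor}/L$ are tight on $[0,1]$, and by rescaling on every $[0,S]$.

Finally, suppose that $|z_n|\le H\sqrt SL$ for $n\le SL^2$. For large $H$ this is likely, whatever $S$ is. Then each of the first $SL^2$ flights lasts at least $c(H\sqrt SL)^{-1/2}$. Together they cover a time $cS^{3/4}H^{-1/2}L^{3/2}$, which is an arbitrarily large multiple of $L^{3/2}$ for large $S$. An interval of length $\delta L^{3/2}$ contains at most $C_{H,S}\delta L^2+1$ of these collisions. Tightness of $Q_L$ follows.
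\end{proof}

Let $\kappa>0$ be the mean per unit area of $\int_{M_z}\tau\rd\mu$ in the field-free billiard. Set
\begin{equation}\label{eq:constants}
a=\frac{A_{11}}\kappa,\qquad a'=\frac{\det A}{\kappa A_{11}},\qquad\gamma=\frac{A_{12}}{A_{11}} .
\end{equation}

\begin{lem}\label{lem:ident}
Let $\lambda_1,\dots,\lambda_k>0$, and let $f_1,\dots,f_k\in C_c^\infty(\R^2)$ be even in $X$. As $L\to\infty$, the $P$-expectation of $\prod_i\int_0^\infty e^{-\lambda_is}f_i(Q_L(s))\rd s$ converges to the corresponding expectation for the process~\eqref{eq:limit}.
\end{lem}
\begin{proof}
Let $z(t)$ be the last peg hit up to time $t$. Up to an error $O(1/L)$, the $i$th factor equals
\[
\Psi_i=\int_0^\infty e^{-\lambda_is}f_i\bigl(z(L^{3/2}s)/L\bigr)\rd s .
\]
For $I\subset\{1,\dots,k\}$, put $\Psi_I=\prod_{i\in I}\Psi_i$ and $\lambda_I=\sum_{i\in I}\lambda_i$. Splitting off the first flight gives
\begin{equation}\label{eq:recursion}
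\Psi_I-\Psi_I\circ T=L^{-3/2}\tau\Bigl(\sum_{i\in I}f_i(z_0/L)\Psi_{I\setminus i}-\lambda_I\Psi_I\Bigr)+O(L^{-3}\tau^2).
\end{equation}

The function $v(z_0)\tau$ is bounded and uniformly Lipschitz in the two endpoints of the flight. In particular it is regular, uniformly in $z_0$. It also follows that the $n$th flight times of two points on a stable leaf differ by at most $C\Lambda^{-n}/v(z_n)$. These differences sum to at most $C/v(z_0)$. The derivative of $\Psi_i$ with respect to each flight time is $O(L^{-3/2})$. Hence $\Psi_I$ is bounded and has defect $(0,Ce_L)$.

Apply Theorem~\ref{thm:hom} with $R=L$ to all the $\Psi_I$. Along a subsequence we get bounded limits $u_I\in\cH$, with $u_\emptyset=1$. By~\eqref{eq:regular},
\[
\int_{M_z}\tau\Psi_I\rd\mu=\bar\Psi_I(z)\int_{M_z}\tau\rd\mu+O(K(z)),
\]
and by~\eqref{eq:K} the errors sum to $o(L^2)$ over $|z|\le\rho L$. The numbers $\int_{M_z}\tau\rd\mu$ are bounded, and they approach their field-free values at large depth, as in~\eqref{eq:deep}. Inserting~\eqref{eq:recursion} in~\eqref{eq:hom} and using the ergodic theorem, we obtain
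\[
\cE(u_I,\zeta)=\kappa\int\Bigl(\sum_{i\in I}f_iu_{I\setminus i}-\lambda_Iu_I\Bigr)\zeta\rd Q .
\]

By Lemma~\ref{lem:resolvent} and induction on $|I|$, the function $u_I$ is continuous and is the $\lambda_I$-resolvent of $\sum_if_iu_{I\setminus i}$ for the limit diffusion. By the Markov property, the expectations of the products for that diffusion satisfy the same recursion. Thus $u_I(0)$ is the required limit, and $u_I$ does not depend on the subsequence.

It remains to evaluate $P(\Psi_I)$. Theorem~\ref{thm:origin} gives $P(\Psi_I)=\av{\bar\Psi_I}_{\rho L}+O(\rho^\alpha)$. Let $L\to\infty$ and then $\rho\to0$. Since the convergence to $u_I$ holds boundedly in $L^2_{\mathrm{loc}}$ and $u_I$ is continuous, $P(\Psi_I)\to u_I(0)$.
\end{proof}

\subsection{Main result and consequences}

\begin{thm}\label{thm:main}
Assume (SA1)--(SA3). There are constants $a,a'>0$ and $\gamma\in\R$, depending only on the law of $\omega$, and a non-random $V_0$, such that the following holds for almost every $\omega$. For every $V\ge V_0$ and every absolutely continuous initial law on the energy surface~\eqref{eq:v}, the process
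\[
Q_L(s)=L^{-1}\bigl(|x(L^{3/2}s)|,\;y(L^{3/2}s)\bigr)
\]
converges in law in $C([0,\infty),\R^2)$, as $L\to\infty$, to the diffusion~\eqref{eq:limit}.
\end{thm}
\begin{proof}
The first collision occurs within bounded time, and its law is absolutely continuous with respect to $\mu$. Such a law is a limit in total variation of measures $P$ as in Section~\ref{sec:origin}, so it suffices to treat these. Lemma~\ref{lem:tight} gives tightness. For every limit point, Lemma~\ref{lem:ident} determines the joint moments of the bounded continuous functionals $\int e^{-\lambda s}f(Q(s))\rd s$. Countably many of these functionals separate continuous paths in the half-plane, so they determine the law.
\end{proof}

\begin{cor}
Under the same assumptions, the depth $|x(t)|/t^{2/3}$ and the speed $|\dot q(t)|/t^{1/3}$ converge in law as $t\to\infty$. The limit densities on $(0,\infty)$ are proportional to
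\[
\exp\Bigl(-\frac{4X^{3/2}}{9a}\Bigr)\qquad\text{and}\qquad w\exp\Bigl(-\frac{4w^3}{9a}\Bigr),
\]
respectively.
\end{cor}
\begin{proof}
Take $L=t^{2/3}$ and $s=1$. The density of $\mathsf R_{9a/8}$ is proportional to $r^{1/3}e^{-4r^2/(9a)}$. Now substitute $X=r^{4/3}$ and $w=X^{1/2}$, and use~\eqref{eq:v}.
\end{proof}

These are the densities found in~\cite{CD} for periodic pegs. The disorder affects them only through the constant $a$.

\appendix
\section{The limit diffusion}\label{sec:limit}
We identify functions on the half-plane $X\ge0$ with their even extensions. Let $\mathsf E_Q$ denote expectation for the diffusion~\eqref{eq:limit}, with the constants~\eqref{eq:constants}, started at $Q$ instead of the origin.

\begin{lem}\label{lem:resolvent}
Let $\lambda>0$, and let $F$ be bounded, continuous and even in $X$. The equation
\[
\cE(u,\zeta)=\kappa\int(F-\lambda u)\zeta\rd Q,\qquad\zeta\in C_c^\infty(\R^2),
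\]
has exactly one bounded solution in $\cH$. It is the continuous function
\[
u(Q)=\mathsf E_Q\int_0^\infty e^{-\lambda s}F(X_s,Y_s)\rd s .
\]
\end{lem}
\begin{proof}
The shear $(X,Y)\mapsto(X,Y-\gamma|X|)$ preserves Lebesgue measure and the space $\cH$. It turns $\cE/\kappa$ into the form
\[
\int|X|^{1/2}\bigl(a(\partial_Xu)^2+a'(\partial_Yu)^2\bigr)\rd Q .
\]
On the half-line, the first term is the Dirichlet form of the reflecting diffusion with generator $a\,\partial_X(X^{1/2}\partial_X)$. In the variable $r=X^{3/4}$ this generator is $\frac{9a}{16}(\partial_r^2+\frac1{3r}\partial_r)$, which is that of $\mathsf R_{9as/8}$. After Fourier transformation in $Y$, the second term becomes the potential $a'k^2X^{1/2}$. The Feynman--Kac formula then identifies the diffusion of the form with~\eqref{eq:limit}.

This process depends continuously in law on its starting point, so $u$ is continuous. If $F$ has compact support, then $u$ is the $L^2$ resolvent of the form, and so it solves the equation. The general case follows by truncating $F$, because testing with $u\zeta^2$ bounds the local energy in terms of $\sup|F|$.

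For uniqueness, let $u\in\cH$ be a bounded solution with $F=0$. Put $g=\exp(-\delta(1+|Q|^2)^{1/4})$, so that $|X|^{1/2}|\nabla g|^2\le C\delta^2g^2$. Test with $ug^2$, first multiplying $g$ by a cutoff and then removing it. This gives $\lambda\kappa\int u^2g^2\le C\delta^2\int u^2g^2$. For small $\delta$ we conclude that $u=0$.
\end{proof}

\end{document}
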